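\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathcal S}
\newcommand{\XX}{\mathcal X}
\newcommand{\m}{\mathfrak m}

\begin{document}
\title[Reduced unitary Whitehead groups]{Reduced unitary Whitehead groups over function fields of $p$-adic curves: all periods and all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F_0$ be a quadratic extension of function fields of $p$-adic curves. We prove that the reduced unitary Whitehead group $SK_1U(A,\tau)$ is trivial for every central simple $F$-algebra $A$ with an $F/F_0$-involution $\tau$. The period of $A$ is arbitrary, the prime $p$ may divide it, and $p=2$ is allowed.
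\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a simply connected absolutely almost simple group over a field $F_0$ of characteristic zero, and let $G(F_0)/R$ be its group of $R$-equivalence classes. When $G$ is isotropic, this is the Whitehead group $G(F_0)/G(F_0)^+$ (\cite[Th\'eor\`eme 7.2]{Gi}). The Kneser--Tits problem asks when it is trivial. Platonov \cite{Pl} showed that it need not be.

In type $A$ the problem is one about algebras. For a central simple algebra $B$, the group $SL_1(B)/R$ is the reduced Whitehead group $SK_1(B)=SL_1(B)/[B^*,B^*]$ (\cite[\S18]{Vo}). Now let $F/F_0$ be a quadratic extension and $A$ a central simple $F$-algebra with an $F/F_0$-involution $\tau$. Write $\Sigma_\tau(A)$ for the subgroup of $A^*$ generated by the symmetric units. The \emph{reduced unitary Whitehead group} is
$$SK_1U(A,\tau)=\{a\in A^*\mid \Nrd(a)\in F_0\}/\Sigma_\tau(A).$$
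It is isomorphic to $SU(A,\tau)(F_0)/R$ (\cite{CM}).

Both groups vanish for algebras of square-free index and over fields of cohomological dimension at most $2$ (\cite{Wa}, \cite{Y1}, \cite{MS}). Suslin \cite{Su} conjectured that $SK_1$ still vanishes in dimension $3$, and the same question arises for $SK_1U$. In dimension $3$, it is known that $SK_1$ vanishes for index $4$ (Rost, Merkurjev \cite{Me}), and there are results on both groups for tame algebras over henselian fields (\cite{Y2}, \cite{So}, \cite{HT}). Over function fields of $p$-adic curves, Bhaskhar \cite[Theorem 13.8]{Bh} proved that $SK_1$ vanishes for odd prime period $\ell\ne p$, provided that the field contains the $\ell^2$-th roots of unity. The closest earlier result is due to Pei.

\begin{theorem}[{\cite[Theorem 9.2]{Pe}}]
Suppose that $F_0$ is the function field of a $p$-adic curve, that $p\neq 2$, and that $A$ has period $2$. Then $SK_1U(A,\tau)$ is trivial.
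\end{theorem}

We remove both restrictions.

\begin{theorem}[cf. Theorem \ref{main}]\label{intro}
Let $p$ be any prime and $F_0$ the function field of a $p$-adic curve. Then $SK_1U(A,\tau)$ is trivial for every quadratic extension $F/F_0$ and every central simple $F$-algebra $A$ with an $F/F_0$-involution $\tau$.
\end{theorem}

This settles the question for these fields. We do not settle it for arbitrary fields of dimension $3$.

The proof has two parts. The unitary part is the norm theorem
\begin{equation}\label{norm}
F_0^*\cap\Nrd(A^*)=\Nrd(\Sigma_\tau(A))
\end{equation}
(Theorem \ref{normthm}), whose hardest case is $p=2$. The other part is the vanishing of $SK_1(A)$. In \cite{Pe} this was available because the index divides $4$. We need it for all indices, so we include a proof (Theorem \ref{sk1}). That proof uses a theorem on $K_2$ of algebras over two dimensional local fields from a recent preprint of Matsukawa \cite{Ma}, stated below as Theorem \ref{mats}. The proof of \eqref{norm} does not use it.

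The paper is organized as follows. Like \cite{Bh} and \cite{Pe}, we use the patching method of Harbater, Hartmann and Krashen. We do not construct field extensions from the ramification of $A$ on a model. We prove local results at all valuations of rank one, choose the patches by compactness, and then patch hermitian matrices and products of elementary matrices. Section \ref{s2} contains a general induction on the period. Sections \ref{s3} and \ref{s4} give the local results, including the wildly ramified cases. Section \ref{s5} classifies hermitian matrices over the fields where the patches overlap. The patches are chosen in Section \ref{s6}, the group $SK_1$ is treated in Section \ref{s7}, and the main theorem is proved in Section \ref{s8}.

\section{Preliminaries}\label{s2}

All fields other than residue fields have characteristic zero. Put $H^3(K)=H^3(K,\mathbb Q/\Z(2))$. Its $n$-torsion subgroup is $H^3(K,\mu_n^{\otimes2})$ (\cite{MS}). Let $B$ be a central simple $K$-algebra of class $\alpha$. If $\lambda\in\Nrd(B^*)$, then $\lambda\cup\alpha=0$ in $H^3(K)$. The converse holds when the index is prime (\cite[Theorem 12.2]{MS}).

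We write $K_1(B)$ additively. Its subgroup $SK_1(B)$ depends only on $\alpha$, is killed by the index, and is the sum of the groups attached to the primary components of $\alpha$. For a finite extension $L/K$, the transfer $\cores:K_1(B_L)\to K_1(B)$ satisfies $\Nrd\circ\cores=N_{L/K}\circ\Nrd$. If $a$ lies in a maximal subfield $M$ of a division algebra $B$, its class is the transfer of $a\in M^*=K_1(B_M)$ (cf. \cite[\S\S22--23]{Dr}).

Let $K/K_0$ be a quadratic \'etale extension and $A$ an Azumaya $K$-algebra with a $K/K_0$-involution $\tau$. Such an involution exists exactly when $\cores_{K/K_0}[A]=0$. For an extension $L/K_0$ put
$$A_L=A\otimes_{K_0}L,\qquad \Sy(A_L)=\Nrd(\Sigma_\tau(A_L))\subset L^*.$$
Hermitian forms over division algebras are diagonalizable. Hence $\Sy(A)$ depends only on the Brauer class of $A$ and contains the reduced norm of every invertible hermitian matrix over $A$ (cf. \cite{Y1}). If $L/K_0$ is finite and $s\in A_L^*$ is symmetric, the Gram matrices of the transfers of $\langle s\rangle$ and $\langle1\rangle$ have reduced norms with ratio $N_{L/K_0}\Nrd(s)$. This gives the norm principle
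\begin{equation}\label{np}
N_{L/K_0}(\Sy(A_L))\subset\Sy(A).
\end{equation}
We say that $A$ has \emph{property} (N) if $K_0^*\cap\Nrd(A^*)=\Sy(A)$. This holds if $K=K_0\times K_0$, and it holds if $SK_1U(A,\tau)=1$. In particular it holds for quaternion algebras (\cite[Proposition 17.27]{KMRT}).

The next lemma is the basic step in the method of Wang, Platonov and Yanchevskii.

\begin{lemma}\label{cyclic}
Let $L/K$ be a cyclic extension with generator $\sigma$ such that $SK_1(B_L)=0$. Let $\eta\in K_1(B_L)$. If $\Nrd(\eta)=\sigma(b)/b$ with $b\in K^*\Nrd(B_L^*)$, then $\cores(\eta)=0$.
\end{lemma}

\begin{proof}
Write $b=f\Nrd(\eta')$ with $f\in K^*$. Then $\eta=\sigma\eta'-\eta'$, and $\cores\circ\sigma=\cores$.
\end{proof}

For an $\ell$-primary class $\alpha$ of period $n>1$, we always write $\alpha_1=(n/\ell)\alpha$.

\begin{lemma}\label{induction}
Let $\mathcal C$ be a class of pairs $(K,\alpha)$, with $\alpha\in\Br(K)$ $\ell$-primary, which is stable under finite extensions of degree prime to $\ell$. Assume that for every $(K,\alpha)\in\mathcal C$ of period $n>1$:

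a) $\alpha_1$ has index $\ell$;

b) $K^*\cup\ell\alpha=H^3(K)[n/\ell]$;

c) if $L/K$ has degree $\ell$ and splits $\alpha_1$, then $(L,\alpha_L)\in\mathcal C$ and $\cores:H^3(L)\to H^3(K)$ is injective.

\noindent Let $(K,\alpha)\in\mathcal C$ and let $A$ represent $\alpha$. Then:

i) the index of $A$ equals its period, and $\Nrd(A^*)=\{\lambda\mid\lambda\cup\alpha=0\}$;

ii) $SK_1(A)=0$;

iii) if $\ell=2$, $A$ has a $K/K_0$-involution and $K_0^*\cup\alpha=0$, then $\Sy(A)=K_0^*$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Over a field $L$ as in c) the period divides $n/\ell$.

i) Such fields exist by a), which gives the first assertion. If $\lambda\cup\alpha=0$, then $\lambda$ is a reduced norm for $\alpha_1$. So $\lambda=N_{L/K}(\mu)$ with $L$ as in c). Then $\mu\cup\alpha_L=0$, hence $\mu$ is a reduced norm, and so is $\lambda$.

ii) We may assume that $A$ is a division algebra. Let $a\in SL_1(A)$ lie in a maximal subfield $M$. After an extension of degree prime to $\ell$ given by a Sylow subgroup, $M$ contains a cyclic extension $L/K$ of degree $\ell$. By i), $L$ splits $\alpha_1$. The class of $a$ is $\cores_{L/K}(\eta)$, where $\Nrd(\eta)=N_{M/L}(a)=\sigma(b)/b$ for some $b\in L^*$. Since $n/\ell$ kills $b\cup\alpha_L$, condition b) gives $f\in K^*$ with
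$$\cores(b\cup\alpha_L)=f\cup\ell\alpha=\cores(f\cup\alpha_L).$$
By c) and i), $b/f$ is a reduced norm. Now apply Lemma \ref{cyclic}.

iii) The quaternion algebra of class $\alpha_1$ has a $K/K_0$-involution and property (N), and its reduced norms include $K_0^*$. Thus $K_0^*$ is generated by norms from quadratic extensions $L/K_0$ such that $LK$ is a quadratic splitting field of $\alpha_1$. For $\mu\in L^*$ we have $\cores_{LK/K}(\mu\cup\alpha_{LK})=N_{L/K_0}(\mu)\cup\alpha=0$. So $L^*\cup\alpha_{LK}=0$, and $\Sy(A_L)=L^*$ by induction. We conclude by \eqref{np}.
\end{proof}

We say that a field $K$ is \emph{of local type} if the following hold for all primes $\ell$ and all finite extensions $L'/L/K$:

(L1) $H^3(L)[\ell]$ has order $\ell$, and $\cores:H^3(L')\to H^3(L)$ is injective;

(L2) every $\alpha\in\Br(L)$ of period $\ell$ has index $\ell$ and satisfies $L^*\cup\alpha\ne0$.

\noindent Lemma \ref{induction} applies to all primary classes over such fields. For b), note that $H^3(K)[n]$ is cyclic and that $K^*\cup\alpha$ contains an element of order $n$. If $K_0$ is of local type, the hypothesis $K_0^*\cup\alpha=0$ in iii) follows from $\cores\alpha=0$.

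\section{Complete discretely valued fields}\label{s3}

Let $K$ be a complete discretely valued field with parameter $\pi$ and group of principal units $U^1_K$. Assume that the residue field $\kappa$ is a global function field or a nonarchimedean local field. A Brauer class is \emph{tame} if it is split by the maximal unramified extension $K^{nr}$, and \emph{wild} otherwise. A tame class is uniquely of the form $\tilde\beta+(\chi,\pi)$, where $\tilde\beta$ lifts $\beta\in\Br(\kappa)$ and $\chi\in H^1(\kappa,\mathbb Q/\Z)$. A primary class can be wild only if it is $p$-primary with $p=\operatorname{char}\kappa$. In that case $[\kappa:\kappa^p]=p$. We use three results of Kato.

(K1) The map $\beta\mapsto\pi\cup\tilde\beta$ identifies $\Br(\kappa)$ with $H^3(K)$, compatibly with corestrictions and with unramified base change (\cite[Theorem 3]{K2}). In particular, $\cores:H^3(L)\to H^3(K)$ is bijective if the residue extension of $L/K$ is trivial or purely inseparable. For a unit $u$, we have $u\cup(\tilde\beta+(\chi,\pi))=\pm(\chi,\bar u)$.

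(K2) A wild class of period $p$ has index $p$ (\cite[\S4, Lemma 5]{K1}).

(K3) Let $\alpha$ be wild and $p$-primary. There are $m\ge1$ and $0\neq\omega\in\Omega^1_\kappa$ such that, for integral $z$, the class $(1+\pi^mz)\cup\alpha$ is the image of $\bar z\omega$ under the surjection $\Omega^1_\kappa\to\Br(\kappa)[p]$. This is the refined Swan conductor \cite[Theorem 5.1, Corollary 5.2, Proposition 6.1]{K3} in the case $\Omega^2_\kappa=0$.

\begin{lemma}\label{units}
Let $\alpha$ be $p$-primary and let $s$ be minimal such that $p^s\alpha$ is tame. Then $U_K^1\cup\alpha=\Br(\kappa)[p^s]$.
\end{lemma}

\begin{proof}
The case $s=0$ is in (K1). Let $s>0$ and $C=U^1_K\cup\alpha$. Since $\Omega^1_\kappa$ has dimension one, $C\supset\Br(\kappa)[p]$ by (K3). By induction $pC=\Br(\kappa)[p^{s-1}]$. The lemma follows.
\end{proof}

Call a $p$-primary class \emph{totally wild} if its period does not drop over $K^{nr}$.

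\begin{lemma}\label{wild}
i) Lemma \ref{induction} applies to the totally wild classes.

ii) If $\kappa$ is local, that is, if $K$ is a two dimensional local field, then $K$ is of local type.
\end{lemma}

\begin{proof}
i) Extensions of degree prime to $p$ preserve total wildness. Conditions a) and b) follow from (K2) and Lemma \ref{units}. A field $L$ as in c) is not unramified, so (K1) gives the injectivity. Over $LK^{nr}$ the period drops by a factor of at most $p$, so $\alpha_L$ is totally wild.

ii) Condition (L1) follows from (K1). For wild classes, (L2) follows from (K2) and Lemma \ref{units}. By local class field theory, a tame class of prime period is unramified or equal to $(\chi,u\pi)$ for a unit $u$. In both cases (L2) follows from (K1).
\end{proof}

For the rest of this section, $\kappa$ is a global field of characteristic $p$. Over such a field reduced norms are surjective and $SK_1$ vanishes. We recall the tame results.

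(T1) If $B$ has index prime to $p$, then $SK_1(B)=0$ (\cite{So}, \cite[Th\'eor\`eme 2.3]{HT}).

(T2) If $K/K_0$ is quadratic with separable residue extension and $A$ is tame, then $SK_1U(A,\tau)=1$ (\cite{Y2}, \cite[Th\'eor\`eme 3.6]{HT}).

\begin{prop}\label{unitnorm}
Let $A$ be a central simple $K$-algebra with $p$-primary class $\alpha$, and let $\lambda\in K$ be a unit with $\lambda\cup\alpha=0$.

i) We have $\lambda\in\Nrd(A^*)$.

ii) If $K/K_0$ is unramified quadratic, $A$ has a $K/K_0$-involution and $\lambda\in K_0$, then $\lambda\in\Sy(A)$.
\end{prop}

\begin{proof}
We prove both statements together, taking $K_0=K$ in i). Let $\kappa_0$ be the residue field of $K_0$.

Suppose that $\alpha=\tilde\beta+(\chi,\pi)$ is tame. Then $(\chi,\bar\lambda)=0$, so $\lambda$ is the norm of a unit from the unramified extension defined by $\chi$. Over that extension $\alpha$ is unramified, and every unit is a reduced norm. This proves i), and (T2) gives ii).

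Suppose next that $\bar\lambda\notin\kappa_0^p$. Choose compatible roots $\mu_j$ with $\mu_j^{p^j}=-\lambda$ and put $L_j=K_0(\mu_j)$. This field has degree $p^j$ and residue field $\kappa_0^{1/p^j}$, and $N_{L_j/K_0}(-\mu_j)=\lambda$. By (K1), $(-\mu_j)\cup\alpha=0$ over $L_jK$. The union of the $L_jK$ is a henselian discretely valued field with perfect residue field, so all its Brauer classes are tame. Thus $\alpha$ is tame over some $L_jK$. The tame case and the norm principle give the result.

Finally suppose that $\bar\lambda\in\kappa_0^p$. It suffices to find a unit $\lambda_0\in K_0$ with $\lambda_0\cup\alpha=0$ and $\bar\lambda_0\notin\kappa_0^p$, because the previous case then applies to $\lambda_0$ and $\lambda\lambda_0$. Write $p^s\alpha=\tilde\beta+(\chi,\pi)$ with $s$ minimal. Some place of $\kappa_0$ splits completely in the separable extension $\kappa(\chi)$. Hence some $z\in\kappa(\chi)$ has norm outside $\kappa_0^p$. Let $\nu\in K$ lift $N_{\kappa(\chi)/\kappa}(z)$. Then $p^s$ kills $\nu\cup\alpha$. By Lemma \ref{units} we may choose the lift so that $\nu\cup\alpha=0$. Take $\lambda_0=N_{K/K_0}(\nu)$. In case ii), $\tau(\nu)\cup\alpha=0$ because the conjugate of $\alpha$ is $-\alpha$.
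\end{proof}

\begin{prop}\label{dvrsk1}
For every central simple $K$-algebra $B$, we have $SK_1(B)=0$.
\end{prop}

\begin{proof}
By (T1), we may assume that $B$ is a division algebra with $p$-primary class $\alpha$. Let $a\in SL_1(B)$ have class $\xi$.

We first arrange that $a$ is a principal unit. Let $\Pi$ be a parameter of $B$ and $Z$ the centre of the residue algebra $\bar B$. The extension $Z/\kappa$ is normal, and conjugation by $\Pi$ induces a generator $\rho$ of its automorphism group (\cite[Proposition 1.5]{TW}). Reducing the determinant of left multiplication by $a$ shows that a $p$-power of $N_{Z/\kappa}\Nrd(\bar a)$ is $1$. Since $Z^\rho/\kappa$ is purely inseparable, $N_{Z/Z^\rho}\Nrd(\bar a)=1$. So $\Nrd(\bar a)=\rho(z)/z$, and $z=\Nrd(\bar u)$ for a unit $u$ of $B$. The residue of $a[\Pi,u]^{-1}$ lies in $SL_1(\bar B)$, so it is a product of commutators. We lift these and divide by them.

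Now $a$ is a principal unit of a maximal subfield, and principal units are norms of principal units in unramified extensions. Hence, for every finite unramified $L/K$,
$$\xi=\cores_{L/K}(\eta),\qquad c:=\Nrd(\eta)\in U^1_L,\qquad N_{L/K}(c)=1.$$
If $L/K$ is Galois, $U_L^1$ is cohomologically trivial. Write $p^s\alpha=\tilde\beta+(\chi,\pi)$ with $s$ minimal. Unramified extensions do not change $s$. We use induction on the product of the orders of $\chi$ and $\beta$. If both vanish, $\alpha$ is totally wild and Lemma \ref{wild} applies.

\emph{Suppose that $\chi\ne0$.} Let $L/K$ be the subextension of degree $p$ of the extension defined by $\chi$. Then $c=\sigma(b)/b$ with $b\in U_L^1$. The class $b\cup\alpha_L\in\Br(\bar L)[p^s]$ is $\sigma$-invariant. Since $\bar L/\kappa$ is cyclic, this class is the restriction of some $\gamma\in\Br(\kappa)$. The field $\kappa(\chi)$ splits $p^s\gamma$, so $p^s\gamma=u\cup p^s\alpha$ for a unit $u\in K$. By Lemma \ref{units}, $\gamma=f\cup\alpha$ for some $f\in uU^1_K$. By Proposition \ref{unitnorm}, $b/f$ is a reduced norm from $B_L$. Lemma \ref{cyclic} and induction give $\xi=0$.

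\emph{Suppose that $\chi=0$ and $\beta\neq0$.} By Artin--Schreier theory and weak approximation, choose $L/K$ unramified with group $G=(\Z/p)^2$, such that the decomposition group $G_v$ equals $G$ at every place $v$ of $\kappa$ with $\beta_v\ne0$. Let $v_0$ be one of these places. The order of $\beta$ drops over every intermediate field other than $K$, so $SK_1$ vanishes over those fields. Lemma \ref{units} and the description of $\Br(\bar L)$ by local invariants give an exact sequence of $G$-modules
$$1\to V\to U^1_L\xrightarrow{\ \cup\alpha\ }\Br(\bar L)[p^s]\cong\bigoplus_{v\ne v_0}(\Z/p^s)[G/G_v]\to0 .$$
Therefore $\hat H^{-1}(G,V)\cong\bigoplus_{v\ne v_0}H_1(G_v,\Z/p^s)$. This group is generated by corestrictions from the subgroups $H\subset G$ of order $p$. As $c\in V$, it follows that $c=\prod_Hc_H$ with $c_H\in V$ and $N_{L/L^H}(c_H)=1$. By Proposition \ref{unitnorm}, $c_H=\Nrd(\eta_H)$ for some $\eta_H\in K_1(B_L)$, and then $\eta=\sum\eta_H$. Each $\cores_{L/L^H}(\eta_H)$ lies in $SK_1(B_{L^H})=0$. Thus $\xi=0$.
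\end{proof}

\begin{prop}\label{dvrN}
Let $K/K_0$ be a quadratic extension of complete discretely valued fields, and let $A$ have a $K/K_0$-involution $\tau$ and $2$-primary class $\alpha$. Then $A$ has property {\rm (N)}.
\end{prop}

\begin{proof}
By (T2) we may assume $p=2$. The extension $K/K_0$ is unramified, totally ramified, or \emph{fierce}, meaning that its residue extension is inseparable. In the last two cases $K_0^*\cup\alpha=0$, by (K1) and $\cores\alpha=0$.

We claim that $\Sy(A)$ contains all units of $K_0$ in the totally ramified case, and equals $K_0^*$ in the fierce case. We use induction on the period, together with \eqref{np}. If $\alpha=0$ or $\alpha_1$ is wild, then $\alpha$ is totally wild and Lemma \ref{induction} iii) applies. So let $\alpha_1$ be tame.

In the totally ramified case, write $\alpha_1=\tilde\beta+(\chi,\pi)$. Then $0=\cores\alpha_1=(\chi,N_{K/K_0}\pi)$, so $\chi=0$. The group $\kappa^*$ is generated by norms from separable splitting fields of $\beta$. So the units of $K_0$ are generated by norms of units from unramified extensions $L/K_0$ such that $LK$ splits $\alpha_1$. Since $LK/L$ is totally ramified, induction applies.

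In the fierce case, let $\pi$ be any parameter of $K_0$. It is also a parameter of $K$. From $\pi\cup\alpha_1=0$ we get $\alpha_1=(\chi,-\pi)$ with $2\chi=0$. Put $L=K_0(\sqrt{-\pi})$. Then $LK$ splits $\alpha_1$, the extension $LK/L$ is fierce, and $\pi$ is a norm from $L$. So $\pi\in\Sy(A)$. The parameters generate $K_0^*$, and the claim is proved.

We may now assume that $A$ is a division algebra of degree $n$ and that $K/K_0$ is not fierce. Let $a\in A^*$ with $\Nrd(a)\in K_0$. By the claim and Proposition \ref{unitnorm}, it suffices to make $a$ a unit by multiplying it by an element of $\Sigma_\tau(A)$. Let $w$ be the normalized valuation of $A$ and $\Pi$ a parameter. Since $w(\Pi\tau(\Pi))=2$, we are done if some symmetric element has odd value.

Otherwise $w(u\Pi+\tau(u\Pi))\ge2$ for every unit $u$. Taking first $u=1$, we find that $\tau(u)$ and $\Pi^{-1}u\Pi$ have the same residue for all $u$. Hence $\bar A$ is commutative and $\tau$ acts trivially on $\kappa$. In particular $K/K_0$ is totally ramified. Since $[\kappa:\kappa^2]=2$, the extension $\bar A/\kappa$ is simple, so the residue degree of $A$ is at most $n$. The ramification index is also at most $n$, and the product of the two is $n^2$. So the ramification index is $n$. Then $w(a)=v_K(\Nrd a)$ is even, and a power of $\Pi\tau(\Pi)$ suffices.
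\end{proof}

\section{Valuations of rank one}\label{s4}

From now on $k$ is a $p$-adic field with valuation ring $T$ and parameter $t$, and $E$ is the function field of a geometrically integral curve over $k$.

\begin{prop}\label{nondiscrete}
Let $v$ be a rank one valuation of $E$ which extends that of $k$ and has residue field algebraic over $\mathbb F_p$. Let $K$ be the henselization and $\Gamma\subset\mathbb R$ the value group. If $\Gamma$ has rational rank one, then $\cd K\le2$. Otherwise $K$ is of local type.
\end{prop}

\begin{proof}
Finite extensions of $K$ are fields of the same kind. The field $K^{nr}=Kk^{nr}$ has cohomological dimension at most $2$. So the Hochschild--Serre spectral sequence and \cite{MS} give
$$H^3(K)[\ell]=H^1(\Delta,K_2(K^{nr})/\ell),\qquad \Delta=\operatorname{Gal}(K^{nr}/K)\subset\hat\Z .$$
If $\Delta$ has order prime to $\ell$, this group is zero. Otherwise it is the group of coinvariants. There, a symbol $\{u,a\}$ with $u$ a unit vanishes: if $u,a$ lie in a finite unramified extension $K'$, then $u$ is a norm from the unramified extension of $K'$ of degree $\ell$. Hence $H^3(K)[\ell]$ is a quotient of $\bigwedge^2(\Gamma/\ell)$. This proves the first assertion.

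Suppose that the rational rank is two. Start with a regular model of $E$ and blow up the centre of $v$ repeatedly. The local rings $R_i$ at the centres have the valuation ring as their union (\cite[Lemma 12]{Ab}). Applying embedded resolution to two functions with independent values, we find that some $R_i$ has regular parameters $x,y$ with independent values. All later $R_i$ have the same finite residue field, and have regular parameters which are Laurent monomials in $x,y$. The valuation ring of $K$ is the union of the henselizations $R_i^h$. Modulo any power of the maximal ideal, an element of $R_i^h$ is a sum of distinct monomials whose coefficients are roots of unity of order prime to $p$. Thus $\Gamma=\Z v(x)\oplus\Z v(y)$, and the values of $R_i^h$ form a closed discrete subset of $\mathbb R$.

Call $(w,z)$ a \emph{basic pair} if $v(w),v(z)$ form a basis of $\Gamma/\ell$. Let $\chi$ be an unramified character of order $\ell$. Reduced norms from the cyclic algebra $(\chi,w)$ have values in $\Z v(w)+\ell\Gamma$. Therefore
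\begin{equation}\label{nonzero}
z\cup(\chi,w)\neq0\quad\text{for every basic pair }(w,z).
\end{equation}
So $H^3(K)[\ell]$ has order $\ell$. Corestriction is surjective on these groups because $\cd K\le3$, and hence it is injective. This proves (L1).

To prove (L2), we may assume $\mu_\ell\subset K$, using (L1). Then $\Br(K)[\ell]$ is generated by symbols $(a,b)$. Let $u_0$ be a unit whose $\ell$-th root generates the unramified extension of degree $\ell$. We show that every $\alpha$ of period $\ell$ has one of the forms
\begin{equation}\label{forms}
(u_0,z),\qquad (w,z),\qquad (1-w,z),
\end{equation}
where $(w,z)$ is a basic pair. The third form occurs only for $\ell=p$, with $0<v(w)<e:=pv(p)/(p-1)$. For $\ell\ne p$ the assertion is immediate, since $u_0,x,y$ generate $K^*/K^{*\ell}$.

Let $\ell=p$. We use the unit filtration, as Kato \cite{K1} does for discrete valuations. For $\gamma>0$ put $U^\gamma=\{u\mid v(u-1)\ge\gamma\}$, and let $\mathcal B^\gamma$ be generated by the symbols $(u,a)$ with $u\in U^\gamma$. For $\gamma>e$ we have $U^\gamma\subset K^{*p}$ and $\mathcal B^\gamma=0$. We may take $u_0\in U^e$, and it generates $U^e$ modulo $p$-th powers. The Steinberg relation for $a(1-b)$ gives
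\begin{equation}\label{steinberg}
(1-a,1-b)=-\Big(1+\frac{ab}{1-a},\,a(1-b)\Big).
\end{equation}
In particular $(U^\gamma,U^\delta)\subset\mathcal B^{\gamma+\delta}$.

\emph{Claim. For a basic pair $(w,z)$, every element of $\mathcal B^\gamma$ equals $(u_1,w)+(u_2,z)$ with $u_1,u_2\in U^\gamma$.}

For the pair $(x,y)$, it suffices to treat $(u,u')$ with $u\in U^\gamma$ and $u'$ a principal unit. Choose $R_i^h$, with maximal ideal $\m$, such that $u,u'\in1+\m$. Put $\delta=\min v(\m)$. Modulo $p$-th powers, $u'$ is a product of elements $1-b$, where $b\in\m$ is a monomial times a root of unity of order prime to $p$. By \eqref{steinberg}, $(u,1-b)=(u'',b)+(u'',u)$ with $u''\in U^{\gamma+\delta}\cap(1+\m)$. The first term has the required shape. We repeat the argument on the second term, with the same $\m$, and it vanishes after finitely many steps. For a general basic pair, $x,y\in w^{\Z}z^{\Z}K^{*p}U^\delta$ for some $\delta>0$. So the claim holds modulo $\mathcal B^{\gamma+\delta}$ for every $\gamma$, and we iterate. This proves the claim.

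Every $\alpha$ is congruent to some $(x^j,y)$ modulo some $\mathcal B^\epsilon$. If $p\nmid j$, then $\alpha=(w,z)+(u_1,w)+(u_2,z)$ with $(w,z)$ basic and $u_1,u_2\in U^\epsilon$. So $\alpha\equiv(wu_2,z/u_1)$ modulo $\mathcal B^{2\epsilon}$. Iteration gives the second form in \eqref{forms}.

If $p\mid j$, then $\alpha=(u_1,x)+(u_2,y)$ with $u_1,u_2\in1+\m$, for some fixed $R^h_i$. Choose such an expression with $\gamma=\min(v(u_1-1),v(u_2-1))$ maximal. If $\gamma=e$, we get the first form. Let $\gamma<e$, and let $\mu\in\m$ be the monomial of value $\gamma$. We have $\gamma\notin p\Gamma$, since otherwise $p$-th powers from $1+\m$ would remove the leading terms of $u_1$ and $u_2$. Choose a monomial $z$ such that $(\mu,z)$ is basic, and rewrite $\alpha=(u_1',\mu)+(u_2',z)$. As $(1-c\mu,\mu)=0$ for $c\in K^{*p}$, we may assume $v(u_1'-1)>\gamma$. By maximality $u_2'=1-w$ with $v(w)=\gamma$. By the claim, for some $\epsilon>0$,
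$$\alpha=(1-w,z)+(u_3,w)+(u_4,z),\qquad u_3,u_4\in U^{\gamma+\epsilon}.$$
Define $b$ by $1+wb/(1-w)=u_3^{-1}$, so that $v(b)\geq\epsilon$. By \eqref{steinberg}, $\alpha\equiv((1-w)u_4,z(1-b))$ modulo $\mathcal B^{\gamma+2\epsilon}$. Iteration gives the third form.

Thus $\alpha$ has index $\ell$. For the first two forms, $K^*\cup\alpha\ne0$ by \eqref{nonzero}. For the third, define $b$ by $1+wb/(1-w)=u_0^{-1}$. Then $v(b)>0$ and $(1-w,1-b)=(u_0,w)$. So $(1-b)\cup\alpha\neq0$, again by \eqref{nonzero}.
\end{proof}

\begin{cor}\label{local}
Let $K$ be the henselization of $E$ at a rank one valuation whose ring contains $T$. Then $SK_1$ vanishes over $K$. Every algebra of $2$-primary class with a unitary involution, over a quadratic \'etale extension of $K$, has property {\rm (N)}.
\end{cor}

\begin{proof}
If the valuation is trivial on $k$, its completion is a two dimensional local field. If it is nontrivial on $k$ and its residue field is transcendental over $\mathbb F_p$, it is discrete with global residue field. In these cases the assertions hold over the completion, by Section \ref{s3} and Lemma \ref{induction}. For a given element, each assertion says that some variety has a rational point. So it descends to $K$ by Greenberg's theorem \cite{Gr}. In the remaining case, use Proposition \ref{nondiscrete}, together with Lemma \ref{induction} or the vanishing of $SK_1$ and $SK_1U$ in dimension at most $2$.
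\end{proof}

\section{Two dimensional local fields}\label{s5}

Let $K_0$ be a two dimensional local field and $K=K_0(\sqrt d)$ a quadratic field extension. Let $A$ have a $K/K_0$-involution $\tau$ and $2$-primary class $\alpha$. By Lemmas \ref{induction} and \ref{wild}, $K_0^*\cup\alpha=0$ and $\Sy(A)=K_0^*$.

Let $I(A)$ be the Witt group of hermitian forms on $A$-modules of even length. Such a form is $h=h_0(s\,\cdot,\cdot)$ with $h_0$ hyperbolic and $s$ self-adjoint. Put
$$\disc h=\Nrd(s)\in K_0^*/N_{K/K_0}\Nrd(A^*).$$
This homomorphism is surjective because $\Sy(A)=K_0^*$. It is compatible with Morita equivalence and base change, and it takes transfers to norms. Let $I^2(A)$ be its kernel. If $A$ is split, the Arason invariant of the trace form embeds $I^2(A)$ in $H^3(K_0)[2]\cong\Z/2$, since $\cd K_0=3$.

Let $h_0$ be any hermitian form. A pair $(s,z)$, with $s$ self-adjoint, $z\in K^*$ and $\Nrd(s)=N_{K/K_0}(z)$, defines an $SU(h_0)$-torsor (\cite[\S29]{KMRT}). Let $R(s,z)\in H^3(K_0)$ be its Rost invariant. We use two of its properties (\cite[\S31.B]{KMRT}, \cite[Part II, \S11]{GMS}).

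(R1) Over $K$, the classes $R(s,z)$ and $z\cup\alpha$ generate the same subgroup.

(R2) Over an extension $L$ such that $A_L$ is split, $R(s,z)$ is the Arason invariant of the trace form of $h\perp-h_0$.

The proof below follows the pattern of the exact sequence of Parimala, Sridharan and Suresh \cite[Appendix 2]{BP}, and of \cite[Theorem 3.3]{BST}.

\begin{prop}\label{classif}
If $A$ is not split, then $I^2(A)=0$.
\end{prop}

\begin{proof}
We may assume that $A$ is a division algebra, and we use induction on its degree $n$. As in Lemma \ref{induction} iii), choose a quadratic extension $L/K_0$ such that $M=LK$ is a quadratic splitting field of $\alpha_1$. Let $L'=K_0(\sqrt c)$ be the third quadratic subfield of $M$. Both $A_L$ and $A_{L'}$ have index $n/2$. Let $(V,h)$ be an anisotropic form in $I^2(A)$.

The form $h_{L'}$ is hyperbolic. For $n\ge4$ this holds by induction. For $n=2$, write $\Nrd(s)=N_{K/K_0}(z)$ with $z$ a reduced norm. By (R1), $2R(s,z)=0$. By (L1), $R(s,z)$ vanishes over $L'$, and (R2) applies.

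A Lagrangian of $h_{L'}$ meets $V$ trivially, so it equals $\{r(v)+v\sqrt c\mid v\in V\}$ for an endomorphism $r$ of $V$. It follows that $r^2=c$ and that $r$ is skew-adjoint. The self-adjoint operator $r\sqrt d$ makes $V$ an $A_L$-module of the same length. Hence $h=\varphi_*(h')$ with $h'\in I(A_L)$, where $\varphi:L\to K_0$ is a nonzero linear form with $\varphi(1)=0$. Note that $\varphi_*$ kills every form extended from $K_0$.

Let $\delta$ represent $\disc h'$. Then $N_{L/K_0}(\delta)=N_{K/K_0}(\nu)$ with $\nu\in\Nrd(A^*)$. Since $-1$ is a reduced norm, we may assume that $z=\delta+\nu\in M$ is nonzero. With $f=\operatorname{Tr}_{L/K_0}\delta+\operatorname{Tr}_{K/K_0}\nu$, we compute
$$N_{M/L}(z)=f\delta,\qquad N_{M/K}(z)=f\nu .$$
The second equality and (L1) give $z\cup\alpha_M=0$. So $z$ is a reduced norm from $A_L$. By the first equality, $\disc h'$ is the class of $f^{-1}\in K_0^*$. After changing $h'$ by a form extended from $K_0$, we have $h'\in I^2(A_L)$. If $n\ge4$, this finishes the proof.

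Let $n=2$. Choose $z_1\in K^*$ with $z_1\cup\alpha\ne0$, and a form $h_1=h_0(s_1\cdot,\cdot)$ in $I(A)$ with $\Nrd(s_1)=N_{K/K_0}(z_1)$. By (R1) and (L1), $2R(s_1,z_1)\ne0$. So $R(s_1,z_1)$ is nonzero over $L$. Hence $(h_1)_L$ is the nonzero element of $I^2(A_L)$, and $\varphi_*$ kills this group.
\end{proof}

Now allow $K=K_0\times K_0$, and assume that $\deg A$ is even. For invertible hermitian matrices $s,s'$ over $A$, write $s\sim s'$ if $s'=g^*sg$ with $\Nrd(g)=1$. Permutation matrices have reduced norm $1$, so the classes form a commutative monoid under $\perp$. In its Grothendieck group, let $\mathcal H$ be the subgroup of differences $[s']-[s]$ of matrices with the same size and the same reduced norm. For $f\in K_0^*$ and symmetric $a\in A^*$, put
$$\rho(f,a)=[fa\perp f^{-1}]-[a\perp1]\in\mathcal H .$$

\begin{prop}\label{soft}
The map $\rho$ is locally constant, and its image is $\mathcal H$.
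\end{prop}

\begin{proof}
If $\Nrd(g)=\Nrd(g')$, then $g^*sg\perp s'\sim s\perp g'^*s'g'$. So $[g^*sg]-[s]=\psi(\Nrd g)$ for a homomorphism $\psi$ on $\Nrd(A^*)$. A pair close to $(f,a)$ has the form $(c^2f,g^*ag)$ with $c\in K_0^*$. Passing to it changes both terms of $\rho$ by $\psi(\Nrd g)$. So $\rho$ is locally constant.

If $K$ is split, hermitian matrices of equal size and reduced norm are equivalent, so $\mathcal H=0$. Let $K$ be a field. By Witt cancellation and Hilbert's Theorem 90, the kernel of $\mathcal H\to I^2(A)$ consists of the elements $\psi(z/\tau(z))$ with $z/\tau(z)$ a reduced norm. This condition says that $2(z\cup\alpha)=0$. If $z\cup\alpha=0$, then $z=\Nrd(b)$ for some $b$, and $\psi(z/\tau(z))=0$ because $\operatorname{diag}(b,\tau(b)^{-1})$ preserves the hyperbolic plane. So the kernel has order at most $2$, and it is zero if $A$ is split. Together with Proposition \ref{classif}, this gives $|\mathcal H|\le2$. Since $\rho(1,a)=0$, it remains to find a nonzero value of $\rho$.

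Fix $a$ and an invertible hermitian matrix $w$. Let $R(f)$ be the Rost invariant of the $SU(a\perp1\perp w)$-torsor given by $fa\perp f^{-1}\perp w$ and $z=1$. As $f$ varies, these torsors form a torsor over $\mathbb G_m$ which is trivial at $1$. Hence $R(f)=f\cup\beta$ for a fixed $\beta\in\Br(K_0)$, over all extensions of $K_0$ (\cite[Part I, \S\S9, 11, 12]{GMS}). Let $L$ be the function field of the Weil restriction to $K_0$ of the Severi--Brauer variety of $A$. By (R2), $\beta_L=(d,\Nrd a)$. The kernel of $\Br(K_0)\to\Br(L)$ is generated by $\cores\alpha=0$ (\cite{MT}). So
$$R(f)=f\cup(d,\Nrd a).$$
By (L1), the nonzero element of $H^3(K_0)[2]$ dies over $K$. It is therefore a sum of symbols $f\cup(d,c)$. Since $\Sy(A)=K_0^*$, we can choose $f$ and $a$ with $R(f)\neq0$, independently of $w$. Then $\rho(f,a)\ne0$.
\end{proof}

\section{Choice of patches}\label{s6}

Let $x\in E$ be transcendental over $k$. Put $\Lambda_1=T[[x^{-1}]]$, and let $\Lambda_2=T\langle x\rangle$ be the $t$-adic completion of $T[x]$. Let $\Lambda_{12}$ be the $t$-adic completion of $\Lambda_1[x]$, which is a complete discrete valuation ring. For $i\in\{1,2,12\}$, let $\Phi_i$ be the fraction field of $\Lambda_i$, and put $E_i=E\otimes_{k(x)}\Phi_i$. We call these products of fields the \emph{patches attached to $x$}.

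The factors of $E_{12}$ are two dimensional local fields, and $E_1$ is dense in $E_{12}$. We have $\Lambda_{12}=\Lambda_1+\Lambda_2$ and $E_1\cap E_2=E$ (\cite[\S5]{HH}). For a quasi-trivial $E$-torus $Q$,
\begin{equation}\label{fact}
Q(E_{12})=Q(E_1)Q(E_2),
\end{equation}
by \cite[Theorem 3.6]{HHK1} applied to the Weil restriction of $Q$ to $k(x)$.

The next lemma is a compactness argument of the kind used in \cite{HHKP}.

\begin{lemma}\label{compact}
Let $Z$ be a disjoint union of $E$-varieties which has a point over every henselization as in Corollary \ref{local}. Then $x$ can be chosen so that $Z$ has a point over each factor of $E_1$ and of $E_2$.
\end{lemma}

\begin{proof}
The inverse limit of the closed fibres of the regular projective $T$-models of $E$ is the set of valuation rings dominating $T$. It is compact in the constructible topology. Each such valuation $v$ has a coarsening of rank one, so $Z$ has a point over the henselization at $v$.

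The valuation ring is the union of the local rings at its centres. Hence the point is defined over the function field of a connected \'etale scheme over some model $\XX$, which has a section over a locally closed set $S$ containing the centre of $v$. Let $P$ be a point above $S$ on a model dominating $\XX$. By Hensel's lemma, $Z$ has a point over the fraction field $E_P$ of the completed local ring at $P$. By compactness, there is one model on which $Z(E_P)\neq\emptyset$ for all points $P$ of the closed fibre.

By \cite[Proposition 5.8]{HHK2}, each component of this fibre has a dense affine open subset $U$ such that $Z$ has a point over the patching field $E_U$. By \cite[Proposition 6.6]{HH}, some finite morphism $x$ from the model to $\mathbb P^1_T$ sends the finitely many remaining points to $\infty$. By \cite[Lemma 6.2]{HH}, the factors of $E_1$ are fields $E_P$, and each factor of $E_2$ contains one of the $E_U$.
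\end{proof}

\begin{lemma}\label{slfact}
Let $B$ be a central simple $E$-algebra and $r\ge2$. Then
$$SL_r(B\otimes E_{12})=SL_r(B\otimes E_1)\,SL_r(B\otimes E_2).$$
\end{lemma}

\begin{proof}
We argue as in \cite[Theorem 2.5]{HHK1} and \cite{GP}. Since $SK_1(B\otimes E_{12})=0$, the left side is generated by elementary matrices. By density, it suffices to factor elements close to $1$.

Nilpotent elements span $\mathfrak{sl}_r(B)$. A product of one-parameter unipotent subgroups therefore gives a morphism $\psi:\mathbb A^m\to R_{E/k(x)}SL_r(B)$ which is \'etale at $0$, with $\psi(0)=1$. Near $0$ we have a convergent expansion over $\Phi_{12}$,
$$\psi^{-1}(\psi(a_1)\psi(a_2))=a_1+a_2+\text{terms of higher degree}.$$
Let $N$ be large. Since $\Lambda_{12}=\Lambda_1+\Lambda_2$, successive approximation shows that every element of $t^N\Lambda_{12}^m$ is a value of this series with $a_i\in t^N\Lambda_i^m$.
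\end{proof}

\section{Reduced Whitehead groups}\label{s7}

\begin{theorem}[{Matsukawa, \cite[Theorem 5(1)]{Ma}}]\label{mats}
Let $B$ be a central simple algebra over a two dimensional local field $K$. Then $\Nrd:K_2(B)\to K_2(K)$ is an isomorphism, and $K_2(K)$ is generated by the norms from the finite splitting fields of $B$.
\end{theorem}

The reduced norm takes transfers to norms. So $K_2(B)$ is generated by transfers of products $\eta\cdot\{f\}$, with $L/K$ finite, $\eta\in K_1(B_L)$ and $f\in L^*$. This is the only consequence that we use.

Let $B$ be a central division $E$-algebra. A \emph{word} is a map
$$\phi:B^m\to GL_r(B),\qquad\phi(b_1,\dots,b_m)=e_{i_1j_1}(b_1)\cdots e_{i_mj_m}(b_m),$$
where the $e_{ij}$ are elementary matrices.

\begin{lemma}\label{words}
Suppose that $g\in GL_r(B)$ is a product of elementary matrices over $E_1$ and over $E_2$. After increasing $r$, there are a word $\phi$ and a solution $w_2$ of $\phi(w)=g$ over $E_2$ which is a limit, over $E_{12}$, of solutions over $E_1$.
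\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of sequences in $E_1$ which converge in $E_{12}$, modulo the sequences which are eventually zero. The null sequences form an ideal $\mathcal I=\mathcal I^2$ in the Jacobson radical, and $\mathcal R/\mathcal I=E_{12}$. Put $\mathcal A=B\otimes_E\mathcal R$ and $J=\mathcal I\mathcal A$.

The map $K_2(\mathcal A)\to K_2(\mathcal A/J)$ is surjective. Indeed, consider the transfer of $\eta\cdot\{f\}$ from an extension $L$ of one factor of $E_{12}$. Using split extensions and trivial symbols at the other factors, we may write $L=E_{12}[X]/(P)$ with $P$ monic. Lift $P$ to a monic polynomial over $\mathcal R$. The units representing $\eta$ and $f$ then lift to units. Products and transfers commute with reduction modulo $\mathcal I$, so our generator lifts.

By the exact sequence of an ideal (\cite[Theorem 6.2]{Mi}), $K_1(\mathcal A,J)\to K_1(\mathcal A)$ is injective. Write $g=\phi(w_2)$ over $E_2$ and lift $w_2$ to $\hat w\in\mathcal A^m$. The matrix $\phi(\hat w)^{-1}g$ is elementary over $\mathcal A$ and congruent to $1$ modulo $J$. So it lies in the normal subgroup of the elementary group generated by the $e_{ij}(b)$ with $b\in J$.

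These matrices already generate a normal subgroup. This follows from the Steinberg relations, using $J=J^2$ and $e_{ij}(bb')=[e_{il}(b),e_{lj}(b')]$ to treat conjugation by $e_{ji}(c)$. So $g=\phi(\hat w)\prod e_{ij}(b)$ with all $b\in J$. Append these letters to $\phi$, and append zeros to $w_2$.
\end{proof}

By Tsen's theorem, there is a finite extension $k'/k$ such that $E'=E\otimes_kk'$ splits $B$. The use of flasque resolutions in the next lemma follows \cite{CHH}.

\begin{lemma}\label{small}
For every $r$ there is an integer $N_0$ with the following property. Let $g\in SL_r(B)$, and let $E_1,E_2,E_{12}$ be the patches attached to any $y$. Assume that

i) $k'$ embeds over $k$ in every factor of $E_1$;

ii) $t^{-N_0}(g-1)$ is integral over $k(y)\cap T\langle y\rangle$.

\noindent Then $g$ is trivial in $K_1(B)$.
\end{lemma}

\begin{proof}
Unipotent matrices are trivial in $K_1(B)$, so we may replace $g$ by its semisimple part. Then $g$ lies in a maximal \'etale subalgebra $L$ of $M_r(B)$. Let $\mathcal T$ be the norm one torus of $L\times E'$. Since $E'$ splits $B$, the torus $\mathcal T$ embeds in some $SL_{r'}(B)$, with $(g,1)$ mapping to $\operatorname{diag}(g,1)$. It suffices to prove that $(g,1)$ is $R$-trivial in $\mathcal T(E)$.

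Take flasque resolutions $1\to S\to Q\to\mathcal T\to1$ and $1\to S'\to Q'\to S\to1$, split by the splitting field of $\mathcal T$. Here $Q$ and $Q'$ are quasi-trivial. Over any field, their images consist exactly of the $R$-trivial points (\cite[Th\'eor\`eme 2]{CS}). The integer $n=(r\deg B)!\,[k':k]!$ kills $H^1(\cdot,S)$.

If $N_0$ is large in terms of $n$ and $k$, then by ii) the binomial series gives an $n$-th root of $g$ in $L\otimes E_2$ which is congruent to $1$ modulo $p^2$. Its norm is a root of unity congruent to $1$ modulo $p^2$, hence equal to $1$. So $(g,1)$ is an $n$-th power in $\mathcal T(E_2)$, and it lifts to some $q_2\in Q(E_2)$.

By i), $\mathcal T$ is quasi-trivial over $E_1$. So the first resolution splits there, and $(g,1)$ lifts to some $q_1\in Q(E_1)$. Moreover $S$ is a direct factor of $Q$ over $E_{12}$. So all points of $S(E_{12})$ are $R$-trivial and come from $Q'(E_{12})$. By \eqref{fact}, $q_1^{-1}q_2=s_1s_2$ with $s_i\in S(E_i)$. Then $q_1s_1=q_2s_2^{-1}$ lies in $Q(E)$ and maps to $(g,1)$.
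\end{proof}

\begin{theorem}\label{sk1}
For every central simple $E$-algebra $B$, we have $SK_1(B)=0$.
\end{theorem}

\begin{proof}
We may assume that $B$ is a division algebra. Let $g\in SL_r(B)$ with $r\geq3$. Apply Corollary \ref{local} and Lemma \ref{compact} to the disjoint union of the fibres over $g$ of all words. We obtain patches attached to some $x$ for which Lemma \ref{words} applies. Fix $r$, $\phi$ and $w_2$ as in that lemma, and $N_0$ as in Lemma \ref{small}. Let $\theta\in T[X]$ be the minimal polynomial of an integral generator of $k'/k$. Choose $c\ge1$ such that $t^c$ lies in the ideal $(\theta,\theta')$ of $T[X]$.

Choose bases over $k(x)$, so that elements of $B^m$ become vectors and elements of $M_r(B)$ become matrices over $k(x)$. Let $w_1$ be a solution over $E_1$ with $w_1-w_2$ integral over $\Lambda_{12}$. For $i=1,2$, put
$$\Psi_i(a)=g^{-1}\phi(w_i+a)-1 .$$
This is a polynomial in $a$ over $\Phi_i$ without constant term. Its coefficients have $t$-adic valuation at least $-b$, for some $b\geq0$ independent of $w_1$. Put $N=N_0+b+2c$, and now fix $w_1$ with $w_1\equiv w_2$ modulo $t^N\Lambda_{12}$. Choose $\delta_i\in\Lambda_i\setminus t\Lambda_i$ such that $t^b\delta_i\Psi_i$ has coefficients in $\Lambda_i$.

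For large $j$ we have
$$\Lambda_{12}=\delta_1\Lambda_1+\delta_2\,\theta(x^j)^{-1}\Lambda_2 .$$
By completeness it suffices to check this modulo $t$. There it follows, after multiplication by $\theta(x^j)/\delta_2$, from $\mathbb F_q((x^{-1}))=\mathbb F_q[[x^{-1}]]+\mathbb F_q[x]$, where $\mathbb F_q=T/t$. So there are vectors $a_1$ with entries in $t^N\delta_1\Lambda_1$ and $a_2$ with entries in $t^N\delta_2\theta(x^j)^{-1}\Lambda_2$ such that $w_1+a_1=w_2+a_2$. This common value $w$ lies in $B^m$. It remains to show that $g'=g^{-1}\phi(w)$ is trivial in $K_1(B)$.

We apply Lemma \ref{small} to $g'$ and $y=t^{2c}/\theta(x^j)$. Consider points $x_0\in\bar k$ with $|y(x_0)|\le1$, outside a finite set. Evaluate $g'-1=\Psi_i(a_i)$ at $x_0$, taking $i=2$ if $|x_0|\le1$ and $i=1$ otherwise. This shows that the entries of $t^{-N_0}(g'-1)$ have absolute value at most $1$ at $x_0$. The coefficients of their characteristic polynomials over $k(y)$ are then bounded by $1$ on the disc $|y|\le1$, so they lie in $T\langle y\rangle$. This gives ii).

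For i), let $O$ be the integral closure of $T[[y^{-1}]]$ in a factor of the first patch attached to $y$. It is a complete local domain. Since $\theta(x^j)=t^{2c}y^{-1}$, we have $x^j\in O$, and $\theta'(x^j)$ divides $t^c$ in $O$. Hence $\theta(x^j)\in\theta'(x^j)^2\m_O$. By Hensel's lemma, $\theta$ has a root in $O$.
\end{proof}

\section{The main theorem}\label{s8}

Let $p$ be any prime, $F_0$ the function field of a $p$-adic curve and $F/F_0$ a quadratic field extension. Let $A$ be a central simple $F$-algebra with an $F/F_0$-involution $\tau$.

\begin{theorem}\label{normthm}
Every $\lambda\in F_0^*\cap\Nrd(A^*)$ is a product of reduced norms of $\tau$-symmetric elements.
\end{theorem}

\begin{proof}
Write $[A]=[A']+[A'']$, with $A'$ of $2$-power degree and $A''$ of odd degree. Both algebras have $F/F_0$-involutions, and $\lambda$ is a reduced norm from $A'$. A general symmetric element of $A''$ gives an extension $L/F_0$ of odd degree such that $A''_L$ is split. If $\lambda\in\Sy(A')$, then $\lambda\in\Sy(A_L)$, and $\lambda^{[L:F_0]}\in\Sy(A)$ by \eqref{np}. If $\lambda=\Nrd(a)$, then also $\lambda^2=\Nrd(a\tau(a))\in\Sy(A)$. So we may assume that $A$ has $2$-primary class and even degree.

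Put $E=F_0$. By Corollary \ref{local} and Lemma \ref{compact}, there are patches and hermitian matrices $s_i$ over $A\otimes_EE_i$, for $i=1,2$, with $\Nrd(s_i)=\lambda$. We may assume that they have the same size. By Proposition \ref{soft} and the density of $E_1$, there are $f\in E_1^*$ and a symmetric unit $a\in A\otimes_EE_1$ such that $[s_2]-[s_1]=\rho(f,a)$ over every factor of $E_{12}$. Thus
$$s_1\perp fa\perp f^{-1}\perp w\ \sim\ s_2\perp a\perp1\perp w$$
for some invertible hermitian matrix $w$ over $A\otimes_EE_{12}$, say of size $j$.

Let $H_j=\left(\begin{smallmatrix}0&I_j\\I_j&0\end{smallmatrix}\right)$, which has reduced norm $1$. Block unipotent matrices give $w\perp-w^{-1}\sim H_j$. Add $-a^{-1}\perp-1\perp-w^{-1}$ to both sides. We find that
$$s_1'=s_1\perp fa\perp f^{-1}\perp-a^{-1}\perp-1\perp H_j\quad\text{and}\quad s_2'=s_2\perp H_{j+2}$$
satisfy $s_2'=g^*s_1'g$ over $E_{12}$, with $\Nrd(g)=1$. Each $s_i'$ is defined over $E_i$ and has reduced norm $\lambda$.

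By Lemma \ref{slfact} for the field $F$, we have $g=g_1g_2$, where $g_i$ is defined over $E_i$ and $\Nrd(g_i)=1$. (That lemma does not require $k$ to be the full field of constants.) The hermitian matrix
$$s=g_1^*s_1'g_1=(g_2^{-1})^*s_2'g_2^{-1}$$
is defined over $E_1\cap E_2=F_0$. Hence $\lambda=\Nrd(s)\in\Sy(A)$.
\end{proof}

\begin{theorem}\label{main}
The group $SK_1U(A,\tau)$ is trivial.
\end{theorem}

\begin{proof}
Let $a\in A^*$ with $\Nrd(a)\in F_0$. By Theorem \ref{normthm}, $\Nrd(a)=\Nrd(b)$ for some $b\in\Sigma_\tau(A)$. By Theorem \ref{sk1} for the field $F$, we have $ab^{-1}\in[A^*,A^*]$. This group is contained in $\Sigma_\tau(A)$ by \cite[Proposition 17.26]{KMRT}.
\end{proof}

If the index of $A$ divides $4$, then \cite{Me} can replace Theorem \ref{sk1}, and the proof is independent of \cite{Ma}. By \cite{PS}, this covers period $2$ for every $p$, including $p=2$.

\begin{cor}
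Let $G$ be a simply connected absolutely almost simple group of type $A$ over $F_0$. Then $G(F_0)/R$ is trivial. If $G$ is isotropic, then $G(F_0)=G(F_0)^+$.
\end{cor}

\begin{proof}
The group $G$ is $SL_1(B)$ or $SU(A,\tau)$. Apply Theorems \ref{sk1} and \ref{main} and the identifications recalled in the introduction.
\end{proof}

\end{document}
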